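\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sublinear Dimension Reduction for L1}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that finite subsets of $\ell_1$ can be embedded in sublinear dimension at every constant distortion greater than $1$. Specifically, for each fixed $D>1$, any $n$ vectors can be replaced by vectors with $n^{1/D+o(1)}$ coordinates so that all pairwise $L_1$-differences are preserved up to a factor of $D$. To our knowledge, no bound of the form $o(n)$ was known for any constant $D$, however large. The best previous bounds, such as that of [Newman and Rabinovich, SICOMP 2013], were linear in $n$. Some power of $n$ is necessary, by the $n^{\Omega(1/D^2)}$ lower bound of [Brinkman and Charikar, JACM 2005]. For distortion $1+\eps$ our dimension is $n^{1-\Omega(\eps)}$, and we show that this saving in the exponent is optimal up to a factor of $O(\log(1/\eps))$. We do so by raising the lower bound of [Andoni {\it et al.}, FOCS 2011] from $n^{1-O(1/\log(1/\eps))}$ to $n^{1-O(\eps\log(1/\eps))}$.
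\end{abstract}

\section{Introduction}\label{sec:intro}
Histograms, traffic profiles and feature vectors are routinely compared by their $L_1$-difference, and they often have too many coordinates to work with directly. Sketching offers one remedy. The algorithms of Feigenbaum {\it et al.} \cite{FKSV02}, Indyk \cite{Indyk06}, and Nelson and Woodruff \cite{NW09} compress each vector to a short string, and $\|x-y\|_1$ can be estimated accurately from the strings for $x$ and $y$. However, the estimate comes from taking a median or, in \cite{NW09}, from decoding an error-correcting code. The sketches are therefore not points of $\ell_1$, and cannot be handed to an algorithm that expects such points. For Euclidean distance the Johnson--Lindenstrauss lemma \cite{JL84} avoids this difficulty, since it maps $n$ points into a Euclidean space of dimension $O(\log n)$.

The dimension reduction problem for $\ell_1$ asks how much compression remains possible if the estimate must itself be an $L_1$-difference. Formally, let $\ell_1^k$ be $\R^k$ with the norm $\|x\|_1=\sum_i|x_i|$. A map $f$ from a finite set $X\subset\ell_1$ into $\ell_1^k$ has {\em distortion} at most $D$ if, after rescaling, $\|x-y\|_1/D\le\|f(x)-f(y)\|_1\le\|x-y\|_1$ for all $x,y\in X$. Let $k_D(n)$ be the least $k$ such that every $n$-point set has such a map. The map may depend on $X$ and need not be linear. Indeed, linear maps of constant distortion can require dimension $\Omega(n)$ \cite{CS02,LMN05}.

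Brinkman and Charikar \cite{BC05} ruled out a logarithmic bound by proving $k_D(n)\ge n^{\Omega(1/D^2)}$, and Lee and Naor \cite{LN04} gave a short proof. For small distortion, Andoni, Charikar, Neiman and Nguyen \cite{ACNN11} showed $k_{1+\eps}(n)\ge n^{1-O(1/\log(1/\eps))}$. Regev \cite{Regev13} derived both bounds from one entropy argument.

The upper bounds have been much weaker. Dimension $\binom n2$ suffices for $D=1$ \cite{Ball90}. Schechtman \cite{Schechtman87} obtained $O(n\log n)$ for every fixed $D>1$. Newman and Rabinovich \cite{NR13} proved $k_{1+\eps}(n)=O(n/\eps^2)$ using spectral sparsification \cite{BSS12}. For large $D$, Naor's survey \cite{Naor18} reports a bound of $O(n/D)$ due to Andoni, Naor and Neiman. Logarithmic dimension is possible at distortion $O(\sqrt{\log n})$, by passing through Euclidean space \cite{ALN08,CNR24}. At constant distortion, small dimension was known in special cases, such as trees \cite{LMM13} or a bounded range of distances \cite{KOR00,BG16}. A recent preprint \cite{OpenAI26} obtains dimension $n^{o(1)}$ in $\ell_p$ for every fixed $1<p<\infty$, a statement that is false for $p=1$ by \cite{BC05}. To our knowledge it has remained open whether $k_D(n)=o(n)$ for even one constant $D$.

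In this paper we show that
\[
k_D(n)\le n^{1/D+o(1)}\qquad\text{for every fixed }D>1
\]
(Theorem~\ref{thm:main}). For instance, distortion $2$ is achievable in dimension $n^{1/2+o(1)}$. We also give a simpler construction with $k_D(n)=O(n^{C/D}\log^2n)$ for all $D\ge C$, where $C$ is an absolute constant and $D$ may grow with $n$ (Theorem~\ref{thm:large}). Finally, we improve the lower bound for small distortion (Theorem~\ref{thm:lower}). For every small fixed $\eps>0$ and all large $n$, these results give
\[
n^{1-O(\eps\log(1/\eps))}\ \le\ k_{1+\eps}(n)\ \le\ n^{1-\Omega(\eps)}.
\]
For large $D$ the optimal exponent now lies between $\Omega(1/D^2)$ and $1/D$. We do not close this gap.

The algorithm of \cite{NR13} writes the metric as a weighted sum of cuts and keeps some of the cuts, one per coordinate. This cannot give fewer than $n-1$ coordinates even for $n$ points on a line, because each consecutive pair is separated by only one cut. The line does fit in one dimension, of course, since its cuts can be {\em added} to each other with no cancellation. Our goal is to do something similar for an arbitrary set. Concretely, we construct one random real function $F$ such that $|F(x)-F(y)|$ has about the right expectation and is never more than $n^{1/D+o(1)}$ times too large. Independent copies of $F$ then serve as the coordinates.

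Our first idea is to smooth a cut by averaging it over balls. This spreads its jump over a longer distance, but it inflates short distances by an amount that depends on how quickly the balls grow. The total logarithmic growth is at most $\log n$. Hence, if the radius ranges over a constant fraction of $\log n$ scales, the inflation is a constant factor. Charging to the growth of balls is familiar from random partitions \cite{CKR04,FRT04}, and Lee and Naor \cite{LN05} average over scales in their Lipschitz extension theorem. We apply these ideas to parities of random cuts, as used in \cite{KOR00}, and obtain Theorem~\ref{thm:large}.

To reach distortion close to $1$ we cannot afford a constant factor. We therefore leave the points in place and average over {\em coordinates}. Suppose $X$ lies in a Hamming cube. At most scales, the ball around a point is well described by a constant number of sample points. Coordinates that look the same on all of these samples are nearly interchangeable inside the ball, and they fall into a constant number of classes. Averaging within classes, which is the usual finite-rank approximation in $L_1$, expands no distance. Different balls have different classes, and the main technical step is to pass between them at a cost of only $1+o(1)$.

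We then add up many interchangeable coordinates. Far pairs hardly notice, and close pairs rarely differ in two of the summands. The pairs in an intermediate range of distances may be contracted, but they are not expanded. We place the range at random, so that every pair escapes it with probability $1/D$. This is the source of both the distortion $D$ and the exponent $1/D$.

Our lower bound uses Regev's entropy argument \cite{Regev13} on a smaller point set. The diamond graph of \cite{BC05} repeatedly replaces every edge by a square. We recurse on only two sides of each square, which takes the square root of the number of points and is still enough when $D<3/2$.

\section{Preliminaries}\label{sec:prelim}
We write $\log$ for the base-$2$ logarithm, $[m]$ for $\{1,\ldots,m\}$, and $t_+$ for $\max\{t,0\}$. Throughout, $X$ is a finite subset of $\ell_1$ and $d(x,y)=\|x-y\|_1$. Balls are taken inside $X$: we put $B(x,r)=\{y\in X:d(x,y)\le r\}$ and $V(x,r)=|B(x,r)|$. Once a pair $x\ne y$ has been fixed, we abbreviate $d(x,y)$ to $d$, and $F(x)-F(y)$ to $\Delta F$ for any function $F$ on $X$.

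A {\em cut} is a nonempty proper subset $S$ of $X$. Let $\delta_S(x,y)$ be $1$ if $S$ contains exactly one of $x,y$, and $0$ otherwise. Thresholding each coordinate at each of its values gives weights $w_S\ge0$ with
\begin{equation}\label{eq:cuts}
d(x,y)=\sum_S w_S\,\delta_S(x,y)\qquad\text{for all }x,y\in X.
\end{equation}

We use the Chernoff bound in the following standard form.

\begin{lemma}[Chernoff bound]\label{lem:chernoff}
Let $Y$ be a sum of independent random variables with values in $[0,b]$. If $\mu\ge\E[Y]$ and $0<\eta\le1$, then $\Pr[|Y-\E[Y]|>\eta\mu]\le2\exp(-\eta^2\mu/(3b))$. In particular, for $t>0$ we have $Y\le2\max\{\E[Y],3bt\}$ except with probability $2e^{-t}$.
\end{lemma}

All of our embeddings are obtained by sampling coordinates, through the next lemma.

\begin{lemma}\label{lem:sample}
Let $|X|\le n$, where $n\ge2$, and let $0<\eta\le1/2$. Suppose $F:X\to\R$ is a random function such that for every pair,
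\[
0<\alpha d\le\E|\Delta F|\le\alpha'd,\qquad\text{and always}\qquad|\Delta F|\le\Lambda d .
\]
Then $X$ embeds into $\ell_1^k$ with distortion at most $\frac{\alpha'}{\alpha}\cdot\frac{1+\eta}{1-\eta}$, where $k=O(\Lambda\log n/(\alpha\eta^2))$.
\end{lemma}
\begin{proof}
Let $f=(F_1,\ldots,F_k)/k$ for independent copies $F_i$ of $F$. For a fixed pair, $\|\Delta f\|_1$ is a sum of independent variables in $[0,\Lambda d/k]$, and its mean is $\E|\Delta F|$. By Lemma~\ref{lem:chernoff} it is within a factor $1\pm\eta$ of its mean except with probability $2\exp(-\eta^2\alpha k/(3\Lambda))$. Take a union bound over the pairs.
\end{proof}

\section{Main Embedding Algorithm}\label{sec:body}
Section~\ref{sec:large} gives the simple construction for large distortion. The remaining subsections, which do not depend on it, prove the bound $n^{1/D+o(1)}$.

\subsection{Handling Large Distortion}\label{sec:large}
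The subroutine \textsc{BallAverage} of Figure~\ref{fig:ball} takes a parameter $K\ge16$ and outputs one random coordinate.

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Subroutine \textsc{BallAverage}$(K)$}:
\begin{enumerate}
\addtolength{\itemsep}{-1mm}
\item Let $\mathcal J$ be the set of integers $j$ such that some distance in $X$ lies in $(K^{j-1},K^j]$.
\item For each $j\in\mathcal J$ and each cut $S$, draw an independent Poisson variable $N_{j,S}$ of mean $w_S/K^j$. Set $\Phi_j(x)=K^j$ if $\sum_{S\ni x}N_{j,S}$ is odd, and $\Phi_j(x)=0$ otherwise.
\item Let $A_{j,r}(x)$ be the average of $\Phi_j$ over $B(x,r)$, and set
$G_j(x)=\frac1{\ln K}\int_{K^{j-3}}^{K^{j-2}}A_{j,r}(x)\,\frac{\mathrm{d}r}{r}$.
\item Output $F=\sum_{j\in\mathcal J}s_jG_j$, where the $s_j$ are independent uniform signs.
\end{enumerate}}}
\end{center}
\caption{\textsc{BallAverage} subroutine pseudocode}\label{fig:ball}
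\end{figure}

\begin{theorem}\label{thm:large}
For every $K\ge16$, any $n\ge2$ points of $\ell_1$ embed into $\ell_1^k$ with distortion $O(1+\log n/\log K)$ and $k=O(K^3\log^2n)$. Consequently, there is an absolute constant $C$ such that $k_D(n)=O(n^{C/D}\log^2n)$ for all $D\ge C$.
\end{theorem}
\begin{proof}
A Poisson variable of mean $t$ is odd with probability $(1-e^{-2t})/2$. So by \eqref{eq:cuts}, every pair has $\E|\Delta\Phi_j|=K^j(1-e^{-2d/K^j})/2$. This is always at most $d$, and it is at least $2d/5$ when $d\le K^j$.

Fix a pair $x,y$. For the lower bound, take the $j$ with $K^{j-1}<d\le K^j$. The value $G_j(x)$ is an average of $\Phi_j$ over points within distance $K^{j-2}\le d/16$ of $x$. Thus $\E|G_j(x)-\Phi_j(x)|\le d/16$, and likewise for $y$. Averaging over the other signs and using Jensen's inequality,
\[
\E|\Delta F|\ge\E|\Delta G_j|\ge2d/5-d/8\ge d/4 .
\]

For the upper bounds, let $\tau(r)$ be the total variation distance between the uniform distributions on $B(x,r)$ and $B(y,r)$. When $r\ge d$, both balls contain $B(x,r-d)$ and lie in $B(x,r+d)$. Hence
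\[
\tau(r)\le1-\frac{V(x,r-d)}{V(x,r+d)}\le\ln V(x,r+d)-\ln V(x,r-d).
\]
The right side telescopes on integration, which gives $\int_0^\infty\tau(r)\dd r\le d(1+2\ln n)$.

Let $r\in[K^{j-3},K^{j-2}]$, and couple the two distributions so that they disagree with probability $\tau(r)$. Coupled points are within distance $2r+d$, and $0\le\Phi_j\le K^3r$. Therefore
\[
|\Delta A_{j,r}|\le\tau(r)K^3r\qquad\text{and}\qquad\E|\Delta A_{j,r}|\le\tau(r)(2r+d).
\]
Different values of $j$ use non-overlapping ranges of $r$. The first bound thus gives $|\Delta F|\le K^3d(1+2\ln n)$. For the expectation we use the first bound when $r\le d/K^3$ and the second otherwise:
\[
\E|\Delta F|\le\frac1{\ln K}\left(\int_0^{d/K^3}K^3\dd r+\int_{d/K^3}^d\frac{3d}r\dd r+3\int_d^\infty\tau(r)\dd r\right)=O\!\left(1+\frac{\log n}{\log K}\right)d .
\]
Now apply Lemma~\ref{lem:sample} with $\eta=1/2$. For the last claim, take $K=\max\{16,n^{C/(3D)}\}$ with $C$ large enough.
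\end{proof}

\subsection{Finding Interchangeable Coordinates}\label{sec:local}
In this subsection and the next, $X\subseteq\{0,1\}^m$ and $|X|\le m$. We fix a constant $0<\eta\le1/100$ and assume that $m$ is sufficiently large in terms of $\eta$.

Let $\cP$ be a partition of the coordinate set $[m]$. Pick $i\in[m]$ uniformly, and then pick $i'$ uniformly from the part containing $i$. Note that $i'$ is also uniform in $[m]$. We measure how much this exchange disturbs a point $x$ by
\[
e(\cP,x)=m\cdot\Pr[x_i\ne x_{i'}].
\]
If $x'\in\{0,1\}^m$ is constant on every part, then $x_i\ne x_{i'}$ forces $x$ to differ from $x'$ at $i$ or at $i'$. Hence
\begin{equation}\label{eq:disturb}
e(\cP,x)\le2\|x-x'\|_1 .
\end{equation}

The subroutine \textsc{LocalPartitions} of Figure~\ref{fig:local} takes a scale $0<R\le m$. It gives each point a distribution over partitions that have large parts and disturb that point only slightly. It uses the parameters
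\[
\sigma=Rm^{-2\eta},\quad J=\ceil{\eta\log m},\quad\rho_j=2^{-j}R,\quad Q=\ceil{6\ln m},\quad\kappa=2^{-3/\eta},\quad\gamma=\frac4{\kappa QJ}.
\]
We also fix an integer $h$ such that $\delta=2^{-h}$ is at most $\kappa\eta/144$, and then an integer $M\ge2$ such that
\begin{equation}\label{eq:M}
e^{-\sqrt M}\le\delta\qquad\text{and}\qquad2(h+2)/\log M\le\delta\eta .
\end{equation}
The numbers $\kappa,h,\delta,M$ depend only on $\eta$.

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Subroutine \textsc{LocalPartitions}$(R)$}:
\begin{enumerate}
\addtolength{\itemsep}{-1mm}
\item {\em Open} each triple $z=(j,q,c)\in[J]\times[Q]\times X$ independently with probability $1/V(c,2\rho_j)$. Call $j$ the {\em level} of $z$. Say that $z$ is {\em near} $x$ if $d(x,c)\le\rho_j$, and {\em very near} $x$ if $d(x,c)\le\rho_j/2$.
\item Let $\mathcal Q$ be the event that every $x\in X$ has at most $2Q$ near open triples at each level, and at least $\kappa QJ/2$ very near open triples in total. If $\mathcal Q$ fails, start again.
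\item For each open $z=(j,q,c)$, let $W_z$ consist of $c$ and $M$ independent uniform points of $B(c,2\rho_j)$. Put coordinates $i,i'$ in the same class if $w_i=w_{i'}$ for all $w\in W_z$. Form the partition $\cP_z$ by adding every class of size less than $\sigma$ to one largest class.
\item For each open $z=(j,q,c)$, set $a_z(x)=\gamma\,(1-d(x,c)/\rho_j)_+$.
\item Order the open triples by increasing level, breaking ties arbitrarily. Output the partitions $\cP_z$ and the weights
\[
\lambda_z(x)=\min\Big\{1,\sum_{z'\le z}a_{z'}(x)\Big\}-\min\Big\{1,\sum_{z'<z}a_{z'}(x)\Big\}.
\]
\end{enumerate}}}
\end{center}
\caption{\textsc{LocalPartitions} subroutine pseudocode}\label{fig:local}
\end{figure}

\begin{theorem}\label{thm:local}
The weights output by \textsc{LocalPartitions} are nonnegative, and $\sum_z\lambda_z(x)=1$ for every $x\in X$. Moreover, the following hold for all $x,y\in X$.
\begin{enumerate}
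\addtolength{\itemsep}{-1mm}
\item[(a)] Every part of every $\cP_z$ has size at least $\sigma$.
\item[(b)] At most $N=2QJ$ triples have $\lambda_z(x)>0$, and each of them has $e(\cP_z,x)\le2R$.
\item[(c)] $\sum_z|\lambda_z(x)-\lambda_z(y)|\le d(x,y)/\sigma$.
\item[(d)] $\E\big[\sum_z(\lambda_z(x)-\lambda_z(y))_+\,e(\cP_z,x)\big]\le\eta\,d(x,y)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use two facts about balls. If $(j,q,c)$ is near $x$, then
\begin{equation}\label{eq:balls}
B(x,\rho_j)\subseteq B(c,2\rho_j)\subseteq B(x,4\rho_j).
\end{equation}
Also, since every ball has between $1$ and $m$ points, telescoping gives
\begin{equation}\label{eq:telescope}
\prod_{j=1}^J\frac{V(x,4\rho_j)}{V(x,2^{-g}\rho_j)}\le m^{g+2}\qquad\text{for every integer }g\ge0 .
\end{equation}

We first show $\Pr[\mathcal Q]\ge1/2$. By \eqref{eq:balls}, the expected number of open level-$j$ triples near $x$ is at most $Q$. The expected number very near $x$ is at least $Q\cdot V(x,\rho_j/2)/V(x,4\rho_j)$. By the AM--GM inequality and \eqref{eq:telescope} with $g=1$, these last quantities sum over $j$ to at least $QJm^{-3/J}\ge\kappa QJ$. Lemma~\ref{lem:chernoff} and a union bound now give
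\[
\Pr[\neg\mathcal Q]\le2mJe^{-Q/3}+2me^{-\kappa QJ/12}\le1/2 .
\]
A very near triple has $a_z(x)\ge\gamma/2$. So $\mathcal Q$ implies $\sum_za_z(x)\ge1$, and hence $\sum_z\lambda_z(x)=1$. Clearly $0\le\lambda_z(x)\le a_z(x)$.

Step 3 creates at most $2^{M+1}$ classes, so a largest one has size at least $m/2^{M+1}\ge\sigma$. This proves (a). At most $2^{M+1}\sigma$ coordinates are moved into that class, and any $w\in W_z$ can be made constant on the parts of $\cP_z$ by changing only these coordinates. Since $\rho_J\ge\sigma m^\eta/2$, we have $2^{M+2}\sigma\le\delta\rho_J$ for large $m$. Thus \eqref{eq:disturb} gives, for $z$ of level $j$,
\begin{equation}\label{eq:e}
e(\cP_z,x)\le2\min_{w\in W_z}d(x,w)+\delta\rho_j .
\end{equation}
If $z$ is near $x$, this is at most $3\rho_j\le2R$ because $c\in W_z$. Only near triples can have $\lambda_z(x)>0$, so (b) follows.

Now fix $x\ne y$. We claim that for any nonnegative numbers $b_z$,
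\begin{equation}\label{eq:stick}
\sum_zb_z|\Delta\lambda_z|\le\sum_zb_z|\Delta a_z|+\max_z\Big(b_z\sum_{z'<z}|\Delta a_{z'}|\Big).
\end{equation}
To see this, let $a_z(t)=(1-t)a_z(x)+ta_z(y)$ for $t\in[0,1]$, and define $\lambda_z(t)$ from these values as in Step 5. Let $z^*$ be the first triple at which the partial sums reach $1$. The partial sums are affine in $t$, so $[0,1]$ splits into finitely many intervals on which $z^*$ is constant. On each interval, $\lambda_z(t)$ equals $a_z(t)$ for $z<z^*$, equals $1-\sum_{z'<z^*}a_{z'}(t)$ for $z=z^*$, and equals $0$ for $z>z^*$. Hence $\sum_zb_z|\lambda_z'(t)|$ is at most the right side of \eqref{eq:stick}. The $\lambda_z(t)$ are continuous, so integrating over $t$ proves the claim.

At level $j$, at most $4Q$ open triples have $\Delta a_z\ne0$, and each has $|\Delta a_z|\le\gamma d/\rho_j$. Larger radii come earlier in the order. So for $z$ of level $j$,
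\begin{equation}\label{eq:prefix}
\sum_{z'\le z}|\Delta a_{z'}|\le\sum_{j'\le j}\frac{4Q\gamma d}{\rho_{j'}}\le\frac{32d}{\kappa J\rho_j}.
\end{equation}
Taking all $b_z=1$ in \eqref{eq:stick} gives $\sum_z|\Delta\lambda_z|\le64d/(\kappa J\rho_J)\le d/\sigma$, which is (c).

For (d), take $b_z=e(\cP_z,x)$ if $z$ is near $x$, and $b_z=0$ otherwise. Let $Y=\sum_zb_z/\rho_{j(z)}$, where $j(z)$ is the level of $z$. The sum in (d) involves only triples near $x$, and $b_z\le3\rho_{j(z)}$. By \eqref{eq:stick} and \eqref{eq:prefix}, that sum is at most
\begin{equation}\label{eq:twoterms}
\gamma dY+\frac{96d}{\kappa J}.
\end{equation}
The second term is at most $\eta d/2$ for large $m$.

We bound $\E[Y]$ first in the experiment that omits Step 2. Call a level $j$ {\em crowded} if $V(x,4\rho_j)>\sqrt M\,V(x,\delta\rho_j)$. By \eqref{eq:telescope} with $g=h$ and by \eqref{eq:M}, the number of crowded levels is at most $2(h+2)\log m/\log M\le\delta J$. Suppose $j$ is not crowded, and condition on a level-$j$ triple $z$ near $x$ being open. By \eqref{eq:balls}, each of its $M$ samples lands in $B(x,\delta\rho_j)$ with probability at least $1/\sqrt M$. They all miss with probability at most $e^{-\sqrt M}\le\delta$. By \eqref{eq:e}, the ratio $b_z/\rho_j$ is at most $3\delta$ if some sample lands there, and at most $3$ in any case. Its expectation is therefore at most $6\delta$. Each level has at most $Q$ near open triples in expectation, so
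\[
\E[Y]\le6\delta\cdot QJ+3\cdot Q\delta J=9\delta QJ .
\]
Step 2 conditions on an event of probability at least $1/2$, which at most doubles this. So the first term of \eqref{eq:twoterms} has expectation at most $72\delta d/\kappa\le\eta d/2$, and (d) follows.
\end{proof}

\subsection{Handling the Hamming Cube}\label{sec:cube}
The subroutine \textsc{Merge} of Figure~\ref{fig:merge} takes a scale $R$ and positive integers $u\le m$ and $v$. It samples $u$ coordinates, replaces each by $v$ locally interchangeable ones, and adds up the results. As before, $\sigma=Rm^{-2\eta}$ and $N=2QJ=O(\log^2m)$.

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Subroutine \textsc{Merge}$(R,u,v)$}:
\begin{enumerate}
\addtolength{\itemsep}{-1mm}
\item Run \textsc{LocalPartitions}$(R)$ to obtain the $\cP_z$ and $\lambda_z$.
\item Pick independent uniform coordinates $i(1),\ldots,i(u)\in[m]$.
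\item For each $s\in[u]$, each $t\in[v]$ and each $z$, independently pick $i(s,t,z)$ uniformly from the part of $\cP_z$ that contains $i(s)$.
\item Set $G_{s,t}(x)=\sum_z\lambda_z(x)\,x_{i(s,t,z)}$, and output $F=\frac m{uv}\sum_{s,t}G_{s,t}$.
\end{enumerate}}}
\end{center}
\caption{\textsc{Merge} subroutine pseudocode}\label{fig:merge}
\end{figure}

\begin{lemma}\label{lem:merge}
The output $F$ of \textsc{Merge} takes values in $[0,m]$. For every pair at distance $d$:
\begin{enumerate}
\addtolength{\itemsep}{-1mm}
\item[(i)] $\E|\Delta F|\le(1+2\eta)d$;
\item[(ii)] $\E|\Delta F|\ge d\,(1-(u-1)d/m)-4R$;
\item[(iii)] if $u=1$, then $\E|\Delta F|\ge d\,(1-2\eta-3Nvd/\sigma)$.
\end{enumerate}
Furthermore, with probability at least $1-m^{-3}$, all pairs satisfy
\begin{equation}\label{eq:height}
|\Delta F|=O\!\left(m^{2\eta}+\frac{m\log^2m}{u\min\{v,\sigma\}}\right)d .
\end{equation}
\end{lemma}
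\begin{proof}
Each $G_{s,t}$ takes values in $[0,1]$, so $F$ takes values in $[0,m]$. Fix $x\ne y$, and let $A$ be the set of $d$ coordinates in which they differ. Put $\nu_z=\min\{\lambda_z(x),\lambda_z(y)\}$ and $\tau=1-\sum_z\nu_z$. By Theorem~\ref{thm:local}(c), $\tau\le d/\sigma$. For fixed $s,t$, write $G=G_{s,t}$, $i=i(s)$ and $i_z=i(s,t,z)$. Then
\begin{equation}\label{eq:split}
\Delta G=\sum_z\nu_z\,(x-y)_{i_z}+\tau\,(x-y)_i+\mathrm{Err},
\end{equation}
where
\[
\mathrm{Err}=\sum_z(\lambda_z(x)-\nu_z)(x_{i_z}-x_i)-\sum_z(\lambda_z(y)-\nu_z)(y_{i_z}-y_i).
\]
Let $\E'$ denote expectation conditioned on the outcome of Step 1. Under this conditioning $i$ and each $i_z$ are uniform in $[m]$, and $m\E'|x_{i_z}-x_i|=e(\cP_z,x)$. We apply part (d) of Theorem~\ref{thm:local} to both $(x,y)$ and $(y,x)$, and separately apply parts (b) and (c). This gives
\begin{equation}\label{eq:err}
m\,\E|\mathrm{Err}|\le2\eta d\qquad\text{and}\qquad m\,\E'|\mathrm{Err}|\le2Rd/\sigma=2m^{2\eta}d .
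\end{equation}

The first two terms of \eqref{eq:split} form a convex combination of uniformly distributed entries of $x-y$. Their sum thus has expected absolute value at most $d/m$, even under $\E'$. Together with \eqref{eq:err}, this proves (i).

For (ii), let $F_0(x)=\frac mu\sum_sx_{i(s)}$. Theorem~\ref{thm:local}(b) gives $\E|F(x)-F_0(x)|\le2R$, and likewise for $y$. With probability at least $\frac{ud}m(1-(u-1)d/m)$, exactly one $i(s)$ lies in $A$. In that case $|\Delta F_0|=m/u$, and (ii) follows.

For (iii) we may assume $Nvd/\sigma\le1$. Condition on Step 1, and consider the at most $Nv$ pairs $(t,z)$ with $\nu_z>0$. For any one of them, $i(1,t,z)\in A$ with probability $d/m$. Given $i(1)$ and $i(1,t,z)$, each of the other indices lies in $A$ with probability at most $d/\sigma$, by Theorem~\ref{thm:local}(a). So $(t,z)$ is the only pair whose index lies in $A$ with probability at least $\frac dm(1-Nvd/\sigma)$. These events are disjoint for different $(t,z)$, and therefore
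\[
\frac mv\,\E'\Big|\sum_{t,z}\nu_z\,(x-y)_{i(1,t,z)}\Big|\ge(1-\tau)\,d\,(1-Nvd/\sigma).
\]
The other two terms of \eqref{eq:split} change $\E|\Delta F|$ by at most $d^2/\sigma+2\eta d$. Since $\tau\le d/\sigma$ and $Nv\ge1$, we obtain (iii).

It remains to prove \eqref{eq:height}. Condition on Step 1, and let $Y_s=\frac1v\sum_t|\Delta G_{s,t}|$, so that $|\Delta F|\le\frac mu\sum_sY_s$. From the definition of $G$,
\[
|\Delta G|\le\sum_z\nu_z|(x-y)_{i_z}|+\tau .
\]
So, given $i(s)$, the variables $|\Delta G_{s,t}|$ are independent, lie in $[0,1]$, and have mean at most $2d/\sigma$. By Lemma~\ref{lem:chernoff} and $d\ge1$, except with probability $2m^{-8}$ we have $Y_s\le b$, where
\[
b=\frac{48\,d\ln m}{\min\{v,\sigma\}} .
\]
Next, conditioned only on Step 1, the variables $\min\{Y_s,b\}$ are independent. By \eqref{eq:split} and \eqref{eq:err}, each has mean at most $3m^{2\eta}d/m$. By Lemma~\ref{lem:chernoff} again, their sum is at most $6um^{2\eta}d/m+48b\ln m$ except with probability $2m^{-8}$. A union bound over all $s$ and all pairs gives \eqref{eq:height}.
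\end{proof}

We now choose the parameters of \textsc{Merge} at random.

\begin{theorem}\label{thm:cube}
Fix $0<\beta<1$ and $0<\eta\le\min\{1/100,(1-\beta)/3\}$. For all sufficiently large $m$, every $X\subseteq\{0,1\}^m$ with $|X|\le m$ embeds into $\ell_1^k$ with distortion at most $(1+12\eta)/\beta$, where $k=\lfloor m^{\beta+5\eta}\rfloor$.
\end{theorem}
\begin{proof}
Pick $\theta\in[0,1)$ uniformly and set $R=\eta m^\theta$, so that $\sigma=\eta m^{\theta-2\eta}$. Let $F$ be the output of \textsc{Merge}$(R,u,v)$, where
\[
(u,v)=\begin{cases}\big(\ceil{\eta m^{1-\theta-\beta}},\ \ceil{m^\theta}\big)&\text{if }\theta+\beta<1,\\[2pt]\big(1,\ \ceil{m^{1-\beta-3\eta}}\big)&\text{if }\theta+\beta\ge1.\end{cases}
\]
Say that a pair is {\em covered} if $\log_md$ or $1+\log_md$ lies in $[\theta,\theta+\beta]$. Since $0\le\log_md\le1$, every pair is covered with probability exactly $\beta$.

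Fix $\theta$ and a covered pair. We claim that $\E[\,|\Delta F|\mid\theta\,]\ge(1-5\eta)d$. First suppose $m^\theta\le d\le m^{\theta+\beta}$. Then $R\le\eta d$, and $(u-1)d/m\le\eta$ for either choice of $u$. So the claim follows from Lemma~\ref{lem:merge}(ii). Otherwise $\theta+\beta\ge1$ and $d\le m^{\theta+\beta-1}$. Then $u=1$ and $3Nvd/\sigma\le6Nm^{-\eta}/\eta\le\eta$, so the claim follows from Lemma~\ref{lem:merge}(iii). Averaging over $\theta$ and using Lemma~\ref{lem:merge}(i), every pair has
\[
\beta(1-5\eta)\,d\le\E|\Delta F|\le(1+2\eta)\,d .
\]

Next we check that $u\min\{v,\sigma\}\ge m^{1-\beta-3\eta}$ for large $m$. If $\theta+\beta<1$, this holds because $v\ge\sigma$ and $u\sigma\ge\eta^2m^{1-\beta-2\eta}$. If $\theta+\beta\ge1$, it holds by the choice of $v$ and because $\sigma\ge\eta m^{1-\beta-2\eta}$. By \eqref{eq:height}, with probability at least $1-m^{-3}$ all pairs have $|\Delta F|\le m^{\beta+4\eta}d$. When this fails, replace $F$ by the zero function. Doing so lowers each $\E|\Delta F|$ by at most $m^{-2}\le\beta\eta d$.

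Lemma~\ref{lem:sample} now gives dimension at most $m^{\beta+5\eta}$ and distortion at most
\[
\frac{(1+2\eta)(1+\eta)}{\beta(1-6\eta)(1-\eta)}\le\frac{1+12\eta}{\beta}.\qedhere
\]
\end{proof}

\subsection{The Full Algorithm}\label{sec:full}
We return to an arbitrary set $X$ of $n$ points in $\ell_1$. Its distances may span any number of scales, so we first split the metric into pieces that each fit in a Hamming cube of dimension $O(n\log n)$. The algorithm \textsc{L1-Reduce} appears in Figure~\ref{fig:full}. Its parameters $\beta,\eta$ are as in Theorem~\ref{thm:cube}.

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Main Algorithm \textsc{L1-Reduce}}:
\begin{enumerate}
\addtolength{\itemsep}{-1mm}
\item Set $m=\ceil{24\eta^{-2}n\ln n}$ and $p=\ceil{\log(4n/\eta)}$.
\item Put each cut $S$ with $w_S>0$ in {\em group} $j\in\mathbb Z$ if the closest pair it separates has distance in $[2^j,2^{j+1})$. Let $U_j$ be the total weight of group $j$.
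\item From each nonempty group $j$, draw $m$ independent cuts with probabilities proportional to their weights. Let $g_j:X\to\{0,1\}^m$ record membership in these cuts, and put $\tilde d_j(x,y)=\frac{U_j}m\|g_j(x)-g_j(y)\|_1$.
\item Apply Theorem~\ref{thm:cube} to $g_j(X)$ and rescale, obtaining $f_j:X\to\ell_1^k$ with
$\frac\beta{1+12\eta}\,\tilde d_j(x,y)\le\|f_j(x)-f_j(y)\|_1\le\tilde d_j(x,y)$.
\item Output the map $f:X\to\ell_1^{pk}$ whose $r$th block, for $r\in[p]$, is the sum of the $f_j$ with $j\equiv r\pmod p$.
\end{enumerate}}}
\end{center}
\caption{\textsc{L1-Reduce} pseudocode}\label{fig:full}
\end{figure}

\begin{theorem}\label{thm:main}
For every $D>1$ and $\xi>0$ there is an $n_0$ such that any $n\ge n_0$ points of $\ell_1$ embed with distortion at most $D$ into $\ell_1$ of dimension at most $n^{1/D+\xi}$. That is, $k_D(n)\le n^{1/D+o(1)}$.
\end{theorem}
\begin{proof}
Let $T$ be a minimum spanning tree of $X$. For every cut, $T$ contains a shortest edge crossing it. So there are fewer than $n$ nonempty groups, and each cut in group $j$ separates an edge of $T$ of length less than $2^{j+1}$. Summing \eqref{eq:cuts} over those edges gives $U_j\le n2^{j+1}$.

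Let $d_j$ be the part of the sum \eqref{eq:cuts} that comes from group $j$. For a fixed pair, $\tilde d_j$ has mean $d_j$ and is a sum of independent variables in $[0,n2^{j+1}/m]$. By Lemma~\ref{lem:chernoff} with $\mu=d_j+2^j$,
\begin{equation}\label{eq:group}
|\tilde d_j-d_j|\le\eta\,(d_j+2^j)
\end{equation}
except with probability $2\exp(-\eta^2m/(6n))\le2n^{-4}$. So with probability at least $1-1/n$, \eqref{eq:group} holds for all groups and all pairs. Assume that it does.

Fix a pair, and let $2^t\le d<2^{t+1}$. No cut in a group $j>t$ separates the pair, so $d_j=\tilde d_j=0$ for these $j$. Summing \eqref{eq:group} over $j\le t$ gives $|\sum_j\tilde d_j-d|\le3\eta d$. The groups $j\le t-p$ contribute at most $\sum_{j\le t-p}U_j\le n2^{t-p+2}\le\eta d$ to $\sum_j\tilde d_j$. The groups with $t-p<j\le t$ occupy distinct blocks of $f$. By the triangle inequality,
\[
\left(\frac{\beta(1-4\eta)}{1+12\eta}-\eta\right)d\ \le\ \|\Delta f\|_1\ \le\ (1+3\eta)\,d .
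\]

Choose $\beta$ with $1/D<\beta<\min\{1,1/D+\xi/2\}$. The ratio of the upper bound to the lower bound tends to $1/\beta<D$ as $\eta\to0$. We can therefore fix an admissible $\eta\le\xi/20$ for which the distortion is at most $D$. The dimension is at most $pm^{\beta+5\eta}$, which is at most $n^{1/D+\xi}$ for large $n$.
\end{proof}

\begin{remark}
The $o(1)$ term in Theorem~\ref{thm:main} decays very slowly, since Theorem~\ref{thm:local} needs $m$ to be triply exponential in $1/\eta$. Theorem~\ref{thm:large} has no such requirement, and it is the bound to use when $D$ grows with $n$.
\end{remark}

\section{Lower Bound for Small Distortion}\label{sec:lower}
Write $\eps=1-1/D$, so that Theorem~\ref{thm:main} reads $k_D(n)\le n^{1-\eps+o(1)}$. We show that this is nearly optimal for small $\eps$. Let $H$ denote Shannon entropy and $H_2$ the binary entropy function. As in \cite{Regev13}, we use the following standard fact.

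\begin{lemma}[Fano's inequality]\label{lem:fano}
If a random bit $b$ can be predicted from a random variable $Y$ with error probability at most $q\le1/2$, then $H(b\mid Y)\le H_2(q)$.
\end{lemma}

\begin{theorem}\label{thm:lower}
Let $1<D<3/2$ and $\eps=1-1/D$. For all $n\ge4$,
\[
k_D(n)\ge\frac1D\,(n/4)^{1-H_2(3\eps/2)} .
\]
\end{theorem}
\begin{proof}
Let $m=2^L$ be the power of two with $n/4<m\le n/2$. We identify subsets of $[m]$ with their indicator vectors. For $0\le t\le m$, let $p_t=\{1,\ldots,t\}$. For each dyadic interval $I=\{a+1,\ldots,b\}$ of size at least $2$, let $c=(a+b)/2$ and $q_I=p_a\cup\{c+1,\ldots,b\}$. This gives $2m\le n$ points in all, and we add arbitrary points to make $n$. The points $p_a,p_c,p_b,q_I$ form a square with sides of length $|I|/2$ and diagonals of length $|I|$.

Suppose $f=(f_1,\ldots,f_k)$ satisfies $(1-\eps)d\le\|\Delta f\|_1\le d$ for all pairs. For $I\subseteq[m]$ let
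\[
v_i(I)=\sum_{t\in I}|f_i(p_t)-f_i(p_{t-1})|,
\]
and let $Z=\sum_iv_i([m])$. Then $(1-\eps)m\le Z\le m$. Draw $(i,t)\in[k]\times[m]$ with probability $v_i(\{t\})/Z$. Each value of $t$ has probability at most $1/Z$, so $H(t)\ge L-\log D$. We show that $i$ reveals most of this entropy.

Fix a dyadic interval $I$ as above, with halves $I_0$ and $I_1$. Every number between $f_i(p_a)$ and $f_i(p_b)$ is within $\max\{v_i(I_0),v_i(I_1)\}$ of $f_i(p_c)$. The distance from $f_i(q_I)$ to the nearest such number is
\[
r_i=\tfrac12\big(|f_i(q_I)-f_i(p_a)|+|f_i(q_I)-f_i(p_b)|-|f_i(p_a)-f_i(p_b)|\big),
\]
and $\sum_ir_i\le\eps|I|/2$ by the assumption on $f$. Hence
\begin{equation}\label{eq:square}
\sum_i\max\{v_i(I_0),v_i(I_1)\}\ge\|f(p_c)-f(q_I)\|_1-\sum_ir_i\ge(1-3\eps/2)\,|I| .
\end{equation}

Now reveal the $L$ bits of $t-1$, starting with the most significant. The bits seen so far specify a dyadic interval $I$ containing $t$, and the next bit says which half contains $t$. Given $i$, predict the half on which $v_i$ is larger. Summing \eqref{eq:square} over the dyadic intervals of a given size shows that the prediction is correct with probability at least $(1-3\eps/2)m/Z\ge1-3\eps/2$. Since $3\eps/2<1/2$, Lemma~\ref{lem:fano} and the chain rule give $H(t\mid i)\le L\cdot H_2(3\eps/2)$. Therefore
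\[
\log k\ge H(i)\ge H(t)-H(t\mid i)\ge L\,(1-H_2(3\eps/2))-\log D .\qedhere
\]
\end{proof}

\end{document}
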